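\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vre}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title[Gowers' problem for sets of positive density]{On a problem of Gowers
for sets of positive density, and Heilbronn's problem for convex hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solan, Solomon and Weiss proved that a Danzer set in $\R^d$ has arbitrarily
many points in ellipsoids of arbitrarily small volume. For $d\ge3$ we remove
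the Danzer hypothesis: positive upper density is enough. For $d\ge4$ it is
enough to have $R^{d-o(1)}$ points in arbitrarily large balls of radius $R$,
and this exponent is optimal. In finite terms, among any $n$ points of
$[0,1]^d$, $d\ge3$, there are $\Omega(\log\log n)$ in a convex set of volume
$o(1/n)$. For each fixed $k$ there are $k$ of the points whose convex hull has
volume at most $n^{-1}(\log n)^{-1+o(1)}$, and $O(n^{-1-c_k})$ with $c_k>0$ if
$d\ge4$. The planar case remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We say that $Y\subseteq\R^d$ \emph{clusters} if, for all $k\in\N$ and
$\vre>0$, some ellipsoid of volume less than $\vre$ contains at least $k$
points of $Y$. Gowers \cite{Go} asked for a set having at least one point, and
at most boundedly many, in each convex set of volume one. Solan, Solomon and
Weiss \cite[Theorem 1.1]{SSW} showed that none exists when $d\ge2$. They
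proved that every \emph{Danzer set}, that is, every set meeting all convex sets
of some fixed volume, clusters.

The Danzer property is very demanding. It is an old question of Danzer whether
a set of finite density can have it. We show that for $d\ge3$ it is not needed,
and that only the number of points matters. Put
\[
N_Y(R)=\sup_{x\in\R^d}\#\bigl(Y\cap B(x,R)\bigr).
\]
The set $Y$ has \emph{positive upper Banach density} if
$\limsup_{R\to\infty}N_Y(R)/R^d>0$. Danzer sets clearly have this property.

\begin{thm}\label{thm:density}
Let $d\ge3$. Every $Y\subseteq\R^d$ of positive upper Banach density clusters.
More generally, $Y$ clusters if there is $\gamma<1$ such that
$N_Y(R)\ge R^d(\log R)^{-\gamma}$ for arbitrarily large $R$.
\end{thm}

Thus for $d\ge3$ the upper bound in Gowers' question, on its own, forces
density zero. From dimension four on we can find the exact threshold for the
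growth exponent
\[
\delta(Y)=\limsup_{R\to\infty}\frac{\log N_Y(R)}{\log R}.
\]

\begin{thm}\label{thm:exponent}
Let $d\ge4$. Every $Y\subseteq\R^d$ with $\delta(Y)\ge d$ clusters. For each
$\eta>0$ there is a set with $\delta(Y)>d-\eta$ which does not cluster.
\end{thm}

Let $G=\SL_d(\R)\ltimes\R^d$ act on $\R^d$ by affine maps. Marklof
\cite[\S20]{Ma} has asked for a classification of the $G$-invariant point
processes. Theorem \ref{thm:density} gives a property that they all share.

\begin{cor}\label{cor:process}
Let $d\ge3$, and let $\xi$ be a point process in $\R^d$ with $G$-invariant law,
which is not almost surely empty. For every ball $B$ and every $k$, the event
$\#(\xi\cap B)\ge k$ has positive probability.
\end{cor}

The proofs are quantitative, and they give bounds in a problem of Heilbronn
type. For $n\ge k>d$, let $\Delta_{k,d}(n)$ be the least $\Delta$ such that any
$n$ points of $[0,1]^d$ include $k$ whose convex hull has volume at most
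$\Delta$. Cutting the cube into slabs gives $\Delta_{k,d}(n)=O(k/n)$.

\begin{thm}\label{thm:finite}
There is an absolute constant $C$ such that, for all $n\ge k>d$,
\begin{itemize}
\item[(a)] if $d\ge3$ and $0<\alpha\le1$, then
$\displaystyle \Delta_{k,d}(n)\le\frac{(C/\alpha)^k}{n(\log n)^{1-\alpha}}$;
\item[(b)] if $d\ge4$, then $\Delta_{k,d}(n)\le C^k\,n^{-1-100^{-k}}$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:loglog}
There is an absolute constant $c>0$ such that for $d\ge3$ and $n\ge3$, any $n$
points of $[0,1]^d$ include $\lfloor c\log\log n\rfloor$ whose convex hull has
volume at most $n^{-1}(\log n)^{-1/4}$.
\end{cor}

By \cite[Theorem 1.4]{SSW}, a set meeting all convex subsets of $[0,1]^d$ of
volume $\vre$ has $\Omega(\log\log(1/\vre))$ points in one of them. For $d\ge3$,
Corollary \ref{cor:loglog} gives the same conclusion for \emph{every} set of at
least $\lfloor1/\vre\rfloor$ points.

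Estimating $\Delta_{3,2}(n)$ is Heilbronn's triangle problem; see
\cite{R1,Sc,R2,CPZ}. For simplices in higher dimension, that is for $k=d+1$,
see \cite{Br,Z}. For $k\ge d+2$, the only asymptotic improvements of the bound
$O(1/n)$ known to us are those of Zakharov \cite{Z}. He obtained power savings
for certain $k\le2d$, including $k\le1.1d$ with $d$ large and $(k,d)=(9,7)$, and
he asked for a power saving for $k=d+2$ in a dimension below seven. Theorem
\ref{thm:finite}(b) gives one for all $k$ as soon as $d\ge4$, though with much
smaller exponents than his in the cases just mentioned.

Our scheme is that of the direct proof in \cite{SSW}. One adds a point to a
group of points near the origin, and then shrinks the enlarged group by an
element of $\SL_d(\R)$. Without the Danzer property, there may be no further
point nearby once this is done. The new ingredient is to choose the element at
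random, so that it contracts a random hyperplane through the origin and the new
point. On average this preserves the density of the set at many distances from
the origin at once, and so the step can be repeated. For $d=3$ we control the
mean, and for $d=4$ also the variance. Three other ideas have precedents.
Projecting along points already chosen is the basis of \cite{Z}. Gaining a
logarithm from a weighted sum over scales goes back to Schmidt \cite{Sc}.
Comparing slabs of two widths in $L^2$ is Roth's method \cite{R2}, developed
further in \cite{CPZ}.

We prove nothing new for $d=2$, and we do not improve the order $\log\log$.
These problems are discussed in \S\ref{sec:questions}. See \cite{A} for a survey
of Danzer's problem and its variants.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, $B(x,r)$ for a closed ball, and
$B_r=B(0,r)$. Logarithms are natural. The letter $C$ and the symbol $O(\cdot)$
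refer to absolute constants unless stated otherwise. Since we will project point
sets, we allow repeated points and count them with multiplicity. By continuity
this does not change $\Delta_{k,d}(n)$.

We quote two results.

\begin{thm}[John \cite{J}]\label{thm:john}
Every convex body $K\subset\R^d$ lies in an ellipsoid of volume at most
$d^d\Vol(K)$.
\end{thm}

\begin{thm}[Lefmann \cite{L}]\label{thm:lefmann}
For $k>d\ge2$ there is $c_{k,d}>0$ such that, for all $n\ge k$, there are $n$
distinct points in $[0,1]^d$, any $k$ of which have a convex hull of volume at
least $c_{k,d}\,n^{-(k-1)/(k-d)}$.
\end{thm}

The second of these is needed only for the example in Theorem
\ref{thm:exponent}.

Let $k\ge2$. Call $Y\subseteq\R^d$ \emph{$k$-thin} if every convex set of volume
at most $1$ contains fewer than $k$ points of $Y$. This property is
$G$-invariant. Let $\nu_{k,d}(V)$ be the largest size of a $k$-thin set
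contained in a $d$-dimensional cube of volume $V$.

\begin{lem}\label{lem:thin}
\begin{itemize}
\item[(a)] If $Y$ is $k$-thin and $K$ is bounded and convex, then
$\#(Y\cap K)\le k(\Vol(K)+1)$. In particular $\nu_{k,d}(V)\le2kV$ for $V\ge1$.
\item[(b)] $\nu_{k,d+1}(V)\le\nu_{k,d}(V)$.
\item[(c)] If $Y$ does not cluster, then some dilate of $Y$ is $k$-thin for some
$k$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), cut $K$ by parallel hyperplanes into at most $\Vol(K)+1$ convex pieces
of volume at most $1$.

For (b), map the cube by a volume preserving affine map onto $Q\times[0,1]$,
where $Q$ is a $d$-dimensional cube of volume $V$, and project to $Q$. The
projection of a $k$-thin set is $k$-thin, because $K\times[0,1]$ has the same
volume as $K$.

For (c), suppose that no ellipsoid of volume less than $\vre$ contains $k$
points of $Y$. By Theorem \ref{thm:john}, the convex hull of any $k$ points of
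$Y$ has volume at least $d^{-d}\vre$. Now dilate.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

By Lemma \ref{lem:thin} it is enough to bound $\nu_{k,3}$ and $\nu_{k,4}$.

\subsection{A first moment argument in dimension three}\label{sec:three}

\begin{prop}\label{prop:three}
For $k\ge2$, $0<\alpha\le1$ and $V\ge e^3$,
\[
\nu_{k,3}(V)\le(C/\alpha)^k\,V(\log V)^{\alpha-1}.
\]
\end{prop}

Fix $\alpha$. For a finite $Y\subset\R^3$ and an interval $I\subset\R$, put
\[
\psi_Y(I)=\sum_{y\in Y,\ \log|y|\in I}|y|^{-3}.
\]
For an evenly spread set, $\psi_Y(I)$ is about the density times the length of
$I$. If $Y$ is $k$-thin and $s\ge0$, then Lemma \ref{lem:thin}(a) gives
\begin{equation}\label{eq:psi}
\psi_Y([s,s+12])\le e^{-3s}\,\#(Y\cap B_{e^{s+12}})\le6e^{36}k.
\end{equation}

Say that $Y$ has \emph{type} $(m,\Phi)$ if there is $T\ge1$ such that
\begin{equation}\label{eq:type}
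\#(Y\cap B_{e^{-3T}})\ge m
\qquad\text{and}\qquad
\psi_Y([0,T])\ge\Phi\,T^\alpha .
\end{equation}
The next lemma adds one point, at the cost of a constant factor in $\Phi$.

\begin{lem}\label{lem:step}
Let $Y\subset\R^3$ be finite, $k$-thin and of type $(m,\Phi)$, where
$\Phi\ge12e^{36}k$. Then $gY$ has type $(m+1,\alpha\Phi/60)$ for some
$g\in\SL_3(\R)$.
\end{lem}

\begin{proof}
Let $T$ be as in \eqref{eq:type}. Among the points of $Y$ with norm in
$[1,e^T]$, let $v$ be a shortest one, and put $s=\log|v|$. Define
\[
u_j=12\,(5/4)^j,\qquad I_j=[s+u_j,\ s+u_{j+1}],
\]
and let $\mathcal J$ be the set of integers $j\ge0$ with $s+u_j\le T$. The
intervals $I_j$, $j\in\mathcal J$, together with $[s,s+12]$, cover $[s,T]$. So by
\eqref{eq:psi} and \eqref{eq:type},
\[
\sum_{j\in\mathcal J}\psi_Y(I_j)\ge\Phi T^\alpha-6e^{36}k\ge\tfrac12\Phi T^\alpha .
\]
On the other hand $u_j\le T$ for $j\in\mathcal J$, and
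$1-(4/5)^\alpha\ge\alpha/5$ by concavity. Hence
$\sum_{j\in\mathcal J}(u_j/3)^\alpha\le5T^\alpha/\alpha$. We can therefore fix
$j\in\mathcal J$ such that, with $u=u_j$ and $T'=u/3$,
\begin{equation}\label{eq:block}
\psi_Y(I_j)\ge\frac{\alpha\Phi}{10}\,(T')^\alpha .
\end{equation}
Note that $T'\ge4$. Put $L=e^{s+u}$, so that $1\le L\le e^T$.

Choose $\theta$ uniformly at random from the unit circle of $v^\perp$. Let
$g_\theta\in\SL_3(\R)$ act as multiplication by $L^{-1}$ on $\theta^\perp$ and by
$L^2$ on $\R\theta$. Since $v\in\theta^\perp$, we have
$|g_\theta v|=e^{-u}=e^{-3T'}$. For $y\in B_{e^{-3T}}$ we have
\[
|g_\theta y|\le L^2e^{-3T}\le e^{-T}\le e^{-3T'} .
\]
As $v\notin B_{e^{-3T}}$, the set $g_\theta Y$ has at least $m+1$ points in
$B_{e^{-3T'}}$, for every $\theta$.

Now let $y\in Y$ satisfy $\log|y|\in I_j$. We have
$\langle y,\theta\rangle=|y'|\cos\omega$, where $y'$ is the projection of $y$ to
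$v^\perp$ and $\omega$ is a uniformly distributed angle. So the event
\[
|\langle y,\theta\rangle|\le L^{-3}|y|
\]
has probability at least $\frac2\pi\arcsin(L^{-3})\ge\frac12L^{-3}$. On this
event $|y|/L\le|g_\theta y|\le\sqrt2\,|y|/L$, and consequently
\[
0\le\log|g_\theta y|\le\frac u4+1\le T',
\qquad
|g_\theta y|^{-3}\ge\tfrac13L^3|y|^{-3}.
\]
Summing over $y$, we see that the expectation of $\psi_{g_\theta Y}([0,T'])$ is
at least $\psi_Y(I_j)/6$. By \eqref{eq:block}, some $g_\theta$ has the required
property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
A $k$-thin set cannot have type $(k,\Phi)$, because $\Vol(B_{e^{-3}})<1$.
Applying Lemma \ref{lem:step} $k-1$ times, we conclude that a finite $k$-thin
set of type $(1,\Phi)$ satisfies
\begin{equation}\label{eq:Phi}
\Phi<12e^{36}k\,(60/\alpha)^k .
\end{equation}

Let $Y\subset[0,R]^3$ be $k$-thin, where $R^3=V$. Write $\#Y=n=\lambda R^3$ and
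$T=\log R\ge1$. For $1\le r\le R$, divide the cube into at most $(3R/r)^3$ cubes
of diameter at most $r$. By the Cauchy--Schwarz inequality, at least
$n\lambda r^3/27$ ordered pairs $(p,y)\in Y\times Y$ satisfy $|y-p|\le r$.
Integrating against $3r^{-4}\,dr$ over $[1,R]$ gives
\[
\sum_{p\in Y}\ \sum_{y\in Y\cap B(p,R)}\max(1,|y-p|)^{-3}\ \ge\ \frac{n\lambda T}{9}.
\]
A unit ball contains at most $6k$ points of $Y$. So there is $p\in Y$ with
$\psi_{Y-p}([0,T])\ge\lambda T/9-6k$. The set $Y-p$ contains the origin, and
hence has type $(1,\ \lambda T^{1-\alpha}/9-6k)$. Now \eqref{eq:Phi} gives
$\lambda T^{1-\alpha}\le(C/\alpha)^k$. Since $T=\frac13\log V$, the proposition
follows.
\end{proof}

\subsection{A second moment argument in dimension four}\label{sec:four}

\begin{prop}\label{prop:four}
For $k\ge2$ and $V\ge1$,
\[
\nu_{k,4}(V)\le C^k\,V^{1-35^{-k}/16}.
\]
\end{prop}

The density may now be as small as a negative power of $V$. Averages no longer
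suffice, since different scales could be populated for different hyperplanes.
We will show that most hyperplanes work for all the relevant scales together.

Write points of $\R^4$ as $y=(x,z)\in\R^3\times\R$. For $a\in\R^3$ and
$\rho,\tau>0$, define a slab and its normalized count by
\begin{gather*}
S(a,\rho,\tau)=\{(x,z):|x|\le\rho,\ |z-a\cdot x|\le\tau\rho\},\\
f_Y(a,\rho,\tau)=\frac{\#(Y\cap S(a,\rho,\tau))}{\tau\rho^4}.
\end{gather*}
If $|a-a'|\le\tau$ then $S(a,\rho,\tau)\subseteq S(a',\rho,2\tau)$, and so
\begin{equation}\label{eq:mono}
f_Y(a',\rho,2\tau)\ge\tfrac12f_Y(a,\rho,\tau).
\end{equation}
We will use the following elements of $\SL_4(\R)$:
\[
h_{a,L}(x,z)=\bigl(L^{-1}x,\ L^3(z-a\cdot x)\bigr).
\]
Directly from the definitions,
\begin{equation}\label{eq:rescale}
f_{h_{a,L}Y}(b,\rho,\tau)=f_Y(a+L^{-4}b,\ L\rho,\ L^{-4}\tau).
\end{equation}
By a \emph{disc} we mean a two-dimensional disc of radius $1/2$ in $\R^3$,
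equipped with area measure.

\begin{lem}\label{lem:variance}
Let $Y\subset\R^4$ be finite and $k$-thin. Let $0<\eta\le\tau\le1$, and suppose
that $A:=\eta\rho^4\ge1$. Then for every disc $D$,
\[
\int_D\bigl|f_Y(a,\rho,\eta)-f_Y(a,\rho,\tau)\bigr|^2\,da
\le Ck^2\bigl(\tau^{1/5}+A^{-1}\bigr).
\]
\end{lem}

\begin{proof}
After applying a shear $h_{a_0,1}$ and a rotation of the $x$-variable, we may
assume that $D$ is centered at the origin and lies in the plane
$\{a_3=0\}$, which we identify with $\R^2$. Fix a $2$-Lipschitz function $\chi$
on $\R^2$ with values in $[0,1]$, equal to $1$ on $D$ and to $0$ for $|a|\ge1$.
Put
\[
\varphi_w=w^{-1}\mathbf 1_{[-w,w]},\qquad \varphi=\varphi_\eta-\varphi_\tau .
\]
Then $\varphi$ is supported in $[-\tau,\tau]$, $\int\varphi=0$ and
$\int|\varphi|\le4$. For $y=(x,z)$ write $\bar x=(x_1,x_2)/\rho$ and
$F_y(a)=\varphi(a\cdot\bar x-z/\rho)$. For $|a|\le1$ we have
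\[
f_Y(a,\rho,\eta)-f_Y(a,\rho,\tau)=\rho^{-4}\sum_{y\in Y'}F_y(a),
\qquad Y'=Y\cap S(0,\rho,2).
\]
Since $\rho\ge1$, Lemma \ref{lem:thin}(a) gives $\#Y'=O(k\rho^4)$. The integral
to be estimated is at most
\begin{equation}\label{eq:expand}
\rho^{-8}\sum_{y,y'\in Y'}\int_{\R^2}\chi\,F_y\,F_{y'}\,da .
\end{equation}
Let $\sigma=\tau^{1/5}$. We split the pairs $(y,y')$ according to the size of
$J=|\det(\bar x,\bar x')|$.

Suppose first that $J>\sigma^2$. Use $s=a\cdot\bar x-z/\rho$ and
$t=a\cdot\bar x'-z'/\rho$ as coordinates on $\R^2$. Then $da=J^{-1}ds\,dt$ and
$|\partial a/\partial s|=|\bar x'|/J\le1/J$. Since $\int\varphi=0$,
\[
\int\chi F_yF_{y'}\,da
=\frac1J\iint\bigl(\chi(a(s,t))-\chi(a(0,t))\bigr)\varphi(s)\varphi(t)\,ds\,dt .
\]
The absolute value of this is at most $32\tau/J^2\le32\sigma$. These pairs
therefore contribute $O(k^2\sigma)$ to \eqref{eq:expand}.

We bound the other pairs pointwise in $a$. Let $\Omega\subseteq B_\rho\subset\R^3$
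be convex, of volume $\kappa\rho^3$. For $w\in\{\eta,\tau\}$, the part of
$S(a,\rho,w)$ lying over $\Omega$ is convex and has volume $2\kappa w\rho^4$. As
$|\varphi|\le\varphi_\eta+\varphi_\tau$, Lemma \ref{lem:thin}(a) yields
\begin{equation}\label{eq:pointwise}
\rho^{-4}\sum_{y\in Y',\ x\in\Omega}|F_y(a)|\le4k\,(\kappa+A^{-1}).
\end{equation}
In particular the sum over all of $Y'$ is $O(k)$. Now if $J\le\sigma^2$, then
either $|\bar x|\le\sigma$, or $|\bar x|>\sigma$ and $\bar x'$ is within distance
$\sigma$ of the line $\R\bar x$. In the first case $x$ lies in a fixed convex set
with $\kappa=O(\sigma)$. In the second case, for each given $x$, the point $x'$
lies in such a set. Apply \eqref{eq:pointwise} to the constrained point, and the
bound $O(k)$ to the other one. This gives
\[
\rho^{-8}\sum_{J\le\sigma^2}|F_y(a)F_{y'}(a)|=O\bigl(k^2(\sigma+A^{-1})\bigr).
\]
Integrating against $\chi$ finishes the proof.
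\end{proof}

Let $M\ge2$ be a parameter. For $N\in\N$ put
\[
\tau_N=M^{-N},\qquad \mathcal R_N=\{M^i:\ i\in\Z,\ 2N\le i\le4N\}.
\]
Call $a\in\R^3$ an \emph{$(N,\beta)$-good slope} for $Y$ if
$f_Y(a,\rho,\tau_N)\ge\beta$ for all $\rho\in\mathcal R_N$. Call $Y$
\emph{$(N,\beta)$-full} if every $a$ with $|a|\le1$ is such a slope.

\begin{lem}\label{lem:zoom}
There is an absolute constant $M_0\ge9$ with the following property. Let
$M\ge M_0$, $\beta\ge k/M$, $N'\in\N$, $N=35N'$ and $L=M^{3N}$. Let
$Y\subset\R^4$ be finite and $k$-thin, and let $D$ be a disc at least half of
whose area consists of $(N,\beta)$-good slopes for $Y$. Then there is $a\in D$
such that $h_{a,L}Y$ is $(N',\beta/8)$-full.
\end{lem}

\begin{proof}
Write $\tau'=\tau_{N'}$ and $\eta=L^{-4}\tau'/2$. Let $\mathcal B$ be a
$(\tau'/2)$-dense subset of the unit ball of $\R^3$ with
$\#\mathcal B=O(M^{3N'})$.

Fix $b\in\mathcal B$ and $\rho'\in\mathcal R_{N'}$, and put $\rho=L\rho'$. Then
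$\rho\in\mathcal R_N$, and
\[
\eta\rho^4=\tfrac12\tau'(\rho')^4\ge\tfrac12M^{7N'},
\qquad
(2\tau_N)^{1/5}\le2M^{-7N'} .
\]
Apply Lemma \ref{lem:variance} to the disc $D+L^{-4}b$, with widths $\eta$ and
$2\tau_N$. By Chebyshev's inequality,
\begin{equation}\label{eq:close}
\bigl|f_Y(a+L^{-4}b,\rho,\eta)-f_Y(a+L^{-4}b,\rho,2\tau_N)\bigr|\le\beta/4
\end{equation}
for all $a\in D$ outside a set of area
$O(k^2\beta^{-2}M^{-7N'})=O(M^{2-7N'})$.

There are $O(N'M^{3N'})$ pairs $(b,\rho')$. The union of the exceptional sets
thus has area $O(N'M^{2-4N'})=O(1/M)$. If $M_0$ is large enough, we can choose
an $(N,\beta)$-good slope $a\in D$ for which \eqref{eq:close} holds for all
$(b,\rho')$.

Since $|L^{-4}b|\le\tau_N$, \eqref{eq:mono} shows that the second term in
\eqref{eq:close} is at least $\beta/2$. So the first term is at least $\beta/4$.
By \eqref{eq:rescale}, this says that
\[
f_{h_{a,L}Y}(b,\rho',\tau'/2)\ge\beta/4
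\qquad\text{for all }b\in\mathcal B,\ \rho'\in\mathcal R_{N'} .
\]
Another use of \eqref{eq:mono} passes from $\mathcal B$ to the whole unit ball,
with width $\tau'$ and lower bound $\beta/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:four}]
Let $Y\subset[0,R]^4$ be $k$-thin, where $R^4=V$, and write $\#Y=\lambda R^4$.
For $0\le m\le k$ put
\[
N_m=35^{k-m},\qquad \beta_m=\frac{8^{-m}\lambda}{648N_0},
\]
and let $M=R^{1/(4N_0)}=V^{35^{-k}/16}$. We have to prove that
$\lambda\le C^k/M$. This is true if $M<M_0$, because $\lambda\le2k$. It is also
true if $\beta_k<k/M$. So we assume that $M\ge M_0$ and $\beta_k\ge k/M$, and we
look for a contradiction.

We claim that for each $1\le m\le k$ there is $Y_m\in GY$ which is
$(N_m,\beta_m)$-full and has at least $m$ points in
\[
K_m=\{(x,z):\ |x|\le M^{-10N_m},\ |z|\le M^{-10N_m}\}.
\]
Since $\Vol(K_k)<1$, the case $m=k$ contradicts $k$-thinness.

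For $m=1$, let $D$ be a disc centered at the origin, and let $\tau=\tau_{N_0}$.
Fix $a\in D$ and $\rho\in\mathcal R_{N_0}$, and note that $\rho\le R$. In the
coordinates $(x,z-a\cdot x)$, the set $Y$ lies in $[0,R]^3\times[-R,2R]$. Divide
this box into at most $108R^4/(\tau\rho^4)$ cells, with sides at most $\rho/2$ in
the first three directions and at most $\tau\rho$ in the last. The cell of a
point $p$ is contained in $p+S(a,\rho,\tau)$. So if $p\in Y$ and
$f_{Y-p}(a,\rho,\tau)<\beta_0$, then the cell of $p$ has fewer than
$\beta_0\tau\rho^4$ points of $Y$. There are thus at most $108\beta_0R^4$ such
$p$.

As $\#\mathcal R_{N_0}\le3N_0$, each $a\in D$ is an $(N_0,\beta_0)$-good slope
for $Y-p$ for all but at most $324N_0\beta_0R^4=\#Y/2$ points $p\in Y$. By
Fubini's theorem, there is $p\in Y$ for which these slopes fill at least half of
$D$. Lemma \ref{lem:zoom}, applied to $Y-p$, produces $Y_1$. It has a point in
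$K_1$ because it contains the origin.

Now suppose that $Y_m$ is given, with $1\le m<k$, and write $N=N_m$. The slab
\[
S(0,M^{2N},\tau_N)=\{|x|\le M^{2N},\ |z|\le M^N\}
\]
contains at least $\beta_mM^{7N}\ge kM^{7N-1}$ points of $Y_m$. By Lemma
\ref{lem:thin}(a), at most $69kM^{4N}$ of them satisfy $|x|\le2M^N$. Hence there
is $v=(x_v,z_v)\in Y_m$ with
\[
2M^N<|x_v|\le M^{2N},\qquad |z_v|\le M^N .
\]
In particular $v\notin K_m$. The plane $\{a:a\cdot x_v=z_v\}$ passes within
distance $1/2$ of the origin, so it contains a disc $D$ lying in the unit ball.
Every point of $D$ is an $(N,\beta_m)$-good slope for $Y_m$. By Lemma
\ref{lem:zoom} there is $a\in D$ such that, with $L=M^{3N}$, the set
$Y_{m+1}=h_{a,L}Y_m$ is $(N_{m+1},\beta_{m+1})$-full.

It remains to count points in $K_{m+1}$. We have $h_{a,L}v=(x_v/L,0)$ and
$|x_v|/L\le M^{-N}$. For $(x,z)\in K_m$ we have $|x|/L\le M^{-N}$ and
\[
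L^3|z-a\cdot x|\le2M^{9N}M^{-10N}=2M^{-N}.
\]
Since $2M^{-N}\le M^{-10N_{m+1}}$, the map $h_{a,L}$ sends $K_m\cup\{v\}$ into
$K_{m+1}$. This proves the claim.
\end{proof}

\subsection{Infinite sets}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Suppose that $Y$ does not cluster. By Lemma \ref{lem:thin}(c) we may replace $Y$
by a dilate which is $k$-thin; this changes the hypothesis only by a constant
factor. By Lemma \ref{lem:thin}(b) and Proposition \ref{prop:three}, for large
$R$,
\[
N_Y(R)\le\nu_{k,3}\bigl((2R)^d\bigr)=O_{k,d,\alpha}\bigl(R^d(\log R)^{\alpha-1}\bigr).
\]
Taking $0<\alpha<\min(1,1-\gamma)$ contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
If $Y$ does not cluster, the same argument with Proposition \ref{prop:four}
gives $\delta(Y)\le d(1-35^{-k}/16)<d$ for some $k$.

For the second statement, choose $k>d$ with $d(k-d)/(k-1)>d-\eta$. Dilating the
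sets of Theorem \ref{thm:lefmann}, we obtain for each $j\ge k$ a $k$-thin set
$Z_j\subset[0,R_j]^d$ of $j$ distinct points, where $R_j$ is a constant multiple
of $j^{(k-1)/(d(k-d))}$. Let $\Lambda$ be large in terms of $d$, and choose
$t_j\ge\max(R_j,\Lambda)$ with $t_{j+1}\ge\Lambda t_j$. Put
\[
Y_j=Z_j+(t_j,t_j^2,\dots,t_j^d),\qquad Y=\bigcup_jY_j .
\]
Then $\delta(Y)\ge d(k-d)/(k-1)>d-\eta$.

Let $j_0<\dots<j_d$ and $y_i\in Y_{j_i}$. The $m$-th coordinate of $y_i$ lies in
$[t_{j_i}^m,2t_{j_i}^m]$. Expand the determinant with rows $(1,y_i)$,
$0\le i\le d$. The diagonal term is at least $\Pi=\prod_it_{j_i}^i\ge\Lambda$,
and every other term has absolute value at most $2^d\Pi/\Lambda$. So for large
$\Lambda$, the points $y_i$ span a simplex of volume greater than $1$. It follows
that a convex set of volume at most $1$ meets at most $d$ of the sets $Y_j$, and
so contains fewer than $dk$ points of $Y$. Thus $Y$ does not cluster.
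\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:process}]
Let $p$ be the probability that $\xi$ meets $[0,1)^d$. By translation invariance
$p>0$. For $R\in\N$, divide $[0,R)^d$ into unit cubes. The proportion of them
which meet $\xi$ has mean $p$, so it is at least $p/2$ with probability at least
$p/2$. Hence, with probability at least $p/2$, this happens for infinitely many
$R$. In that case $\xi$ clusters, by Theorem \ref{thm:density}.

Fix a countable dense subset of $G$. Every ellipsoid of volume less than
$\Vol(B)$ lies in $gB$ for some $g$ in this subset. So for one such $g$, the
event $\#(\xi\cap gB)\ge k$ has positive probability. By invariance we may take
$g$ to be the identity.
\end{proof}

\section{A finitary version and quantitative results}\label{sec:finite}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\Delta=\Delta_{k,d}(n)$, and note that $0<\Delta\le1$. By compactness there
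are $n$ points in $[0,1]^d$, any $k$ of which have a convex hull of volume at
least $\Delta$. Dilating the cube to volume $V=2/\Delta$ turns them into a
$k$-thin set. Hence
\[
n\le\nu_{k,d}(V)\le2kV,\qquad n\Delta=2n/V .
\]

(a) If $n<(21k)^2$, the bound follows from $\Delta\le1$, provided $C$ is large
enough. Otherwise $V\ge n/(2k)\ge\sqrt n\ge e^3$. Lemma \ref{lem:thin}(b) and
Proposition \ref{prop:three} then give
\[
n\Delta\le2(C/\alpha)^k(\log V)^{\alpha-1}\le4(C/\alpha)^k(\log n)^{\alpha-1}.
\]

(b) Put $c_k=35^{-k}/16$. Lemma \ref{lem:thin}(b) and Proposition
\ref{prop:four} give
\[
n\Delta\le2C^kV^{-c_k}\le4kC^kn^{-c_k}.
\]
Since $k\ge5$, we have $c_k\ge100^{-k}$.

In both cases, enlarging $C$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loglog}]
Let $C\ge2$ be the constant of Theorem \ref{thm:finite}. Put
$c=1/(4\log(2C))$ and $k=\lfloor c\log\log n\rfloor$, so that
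$(2C)^k\le(\log n)^{1/4}$. If $k\le d$, any $k$ points have a convex hull of
volume zero. Otherwise apply Theorem \ref{thm:finite}(a) with $\alpha=1/2$.
\end{proof}

\section{Questions and concluding remarks}\label{sec:questions}

\subsection{The plane}
The main case left open is the following.

\begin{question}\label{q:plane}
Does every subset of $\R^2$ of positive upper Banach density cluster?
\end{question}

Roth's bound $\Delta_{3,2}(n)=o(1/n)$ \cite{R1} provides three points in
ellipses of arbitrarily small area. The corresponding bound for $k\ge4$ points
is posed as a problem in \cite[\S7]{CPZ}; see \cite{BG} for recent work on a
related problem about strips.

Our method does not apply, since only one line passes through the origin and the
new point. This is a real obstruction. Once the origin has been chosen,
\S\ref{sec:three} uses thinness only for ellipsoids centered there. But the
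primitive vectors of $\Z^2$ have positive density, and an ellipse $E$ centered
at the origin contains only $O(\Vol(E)+1)$ of them. So an answer to Question
\ref{q:plane} must make further use of ellipses with other centers.

\subsection{Dimension three}
Lemma \ref{lem:variance} needs a two-parameter family of hyperplanes through
two given points. In $\R^3$ there is only a one-parameter family.

\begin{question}
Does Theorem \ref{thm:exponent} hold for $d=3$? Is there, for each $k$, some
$c>0$ with $\Delta_{k,3}(n)=O_k(n^{-1-c})$?
\end{question}

\subsection{The dependence on $k$}
For $d\ge4$, Theorems \ref{thm:finite}(b) and \ref{thm:lefmann} show that the
best power saving for $\Delta_{k,d}$ lies between $100^{-k}$ and $(d-1)/(k-d)$.
We have not tried to optimize the number $100$. The exponential decay arises, as
in \cite{SSW}, because each new point costs a constant factor in the exponent.

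\begin{question}
For fixed $d\ge4$, can $100^{-k}$ in Theorem \ref{thm:finite}(b) be replaced by
a quantity that decays only polynomially in $k$?
\end{question}

This is close in spirit to Linial's question \cite[\S5]{SSW}, whether
$\log\log(1/\vre)$ can be replaced by $\log(1/\vre)$ for $\vre$-nets. Our results
do not settle it.

\begin{thebibliography}{CPZ}

\bibitem[A]{A} F. Adiceam, \emph{Around the Danzer problem and the construction
of dense forests}, arXiv:2010.06756.

\bibitem[BG]{BG} K. Bhowmick and K. K. Gottwald, \emph{On the Motzkin--Schmidt
strip problem}, arXiv:2612.09811.

\bibitem[Br]{Br} P. Brass, \emph{An upper bound for the $d$-dimensional analogue
of Heilbronn's triangle problem}, SIAM J. Discrete Math. \textbf{19} (2005),
192--195.

\bibitem[CPZ]{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{A new upper bound
for the Heilbronn triangle problem}, arXiv:2305.18253.

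\bibitem[Go]{Go} W. T. Gowers, \emph{Rough structure and classification}, in
Visions in Mathematics, Birkh\"auser (2000), 79--117.

\bibitem[J]{J} F. John, \emph{Extremum problems with inequalities as subsidiary
conditions}, in Studies and Essays Presented to R. Courant on his 60th Birthday,
Interscience (1948), 187--204.

\bibitem[L]{L} H. Lefmann, \emph{Distributions of points and large convex hulls
of $k$ points}, in Algorithmic Aspects in Information and Management, Lecture
Notes in Comput. Sci. \textbf{4041}, Springer (2006), 173--184.

\bibitem[Ma]{Ma} J. Marklof, \emph{Kinetic limits of dynamical systems}, in
Hyperbolic Dynamics, Fluctuations and Large Deviations, Proc. Sympos. Pure
Math., Amer. Math. Soc. (2015), 195--223.

\bibitem[R1]{R1} K. F. Roth, \emph{On a problem of Heilbronn}, J. London Math.
Soc. \textbf{26} (1951), 198--204.

\bibitem[R2]{R2} K. F. Roth, \emph{On a problem of Heilbronn, II}, Proc. London
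Math. Soc. (3) \textbf{25} (1972), 193--212.

\bibitem[Sc]{Sc} W. M. Schmidt, \emph{On a problem of Heilbronn}, J. London
Math. Soc. (2) \textbf{4} (1972), 545--550.

\bibitem[SSW]{SSW} O. Solan, Y. Solomon and B. Weiss, \emph{On problems of
Danzer and Gowers and dynamics on the space of closed subsets of $\R^d$},
Int. Math. Res. Not. IMRN (2017); arXiv:1510.07179.

\bibitem[Z]{Z} D. Zakharov, \emph{Upper bounds for Heilbronn's triangle problem
in higher dimensions}, arXiv:2211.15715.

\end{thebibliography}

\end{document}
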